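\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\setlist[itemize]{label=$\triangleright$}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bF}{\mathbf F}

\title[The interface of the stochastic Stefan problem]{Regularity of the interface in the multi-dimensional stochastic Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

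\begin{document}

\begin{abstract}
We study the one-phase Stefan problem in dimension $d\ge2$, driven by nonlinear multiplicative noise that is white in time and smooth in space. We prove that, almost surely and globally in time, the unique weak solution is classical outside a closed set of parabolic dimension at most $d-1$. Away from this set the interface is $C^\infty$ in space and moves according to the Stefan condition. At almost every time the singular set has vanishing $(d-3)$-dimensional Hausdorff measure. In particular, in dimensions two and three the whole interface is a smooth hypersurface at almost every time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a moving boundary problem the region occupied by each phase is one of the unknowns. The standard example is the melting of ice. If the ice is at temperature zero, the temperature $v\ge0$ and the normal velocity $V$ of the interface satisfy the one-phase Stefan problem
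\begin{equation}\label{eq:det}
\partial_tv=\Delta v\quad\text{in }\{v>0\},\qquad V=|\nabla v|\quad\text{on }\partial\{v>0\}.
\end{equation}
In two or more dimensions the interface need not stay smooth, because necks of ice pinch off and fronts collide. Caffarelli \cite{Caf} and Kinderlehrer and Nirenberg \cite{KN} showed that it is smooth outside a closed singular set. Figalli, Ros-Oton and Serra \cite{FRS} proved that this set has parabolic dimension at most $d-1$, and that for $d=3$ the singular times have dimension at most $1/2$. Colombo \cite{Col} obtained smoothness at almost every time for $d=4$, and Mart\'inez and Ros-Oton \cite{MR} extended the bound $d-1$ to parabolic obstacle problems with $C^{2,1}$ obstacles. For partial regularity in deterministic models with source terms see \cite{DMW,CJK}.

The stochastic theory has developed along two separate lines. The first constructs solutions with a sharp interface, in one space dimension. Kim, Zheng and Sowers \cite{KZS} treated the one-phase problem with linear multiplicative noise. Keller-Ressel and M\"uller \cite{KRM} obtained strong solutions of two-phase problems with nonlinear coefficients, up to a possible blow-up time. Further results are in \cite{Mue,HK,LS}. The second line allows several dimensions and constructs weak solutions, without describing the interface. It starts with Barbu and Da Prato \cite{BDP}; see \cite{CEGH,PWZZ} for recent work. Closest to our setting, Barbu \cite{Bar} solved the one-phase problem with linear noise by turning it into a random variational inequality. We know of no result for $d\ge2$ showing that the interface of a stochastic Stefan problem is a hypersurface, or that it has a velocity.

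This paper connects the two lines for the problem
\begin{equation}\label{eq:main}
\begin{aligned}
dv&=[\Delta v+\mu(x,v)]\,dt+\sigma(x,v)\,dW&&\text{in }\{v>0\},\\
V&=|\nabla v|&&\text{on }\partial\{v>0\}.
\end{aligned}
\end{equation}
As in \cite{KRM}, the noise is coloured in space and vanishes on the interface. The main points are the following.
\begin{itemize}
\item In every dimension and for all times, the weak solution is classical outside a closed singular set. The interface is $C^\infty$ in space there, although the temperature is not differentiable in time.
\item The singular set has parabolic dimension at most $d-1$, which is optimal. For $d\le3$ it is empty at almost every time. These conclusions of \cite{FRS} therefore survive the addition of noise.
\item The analysis in \cite{FRS} uses one-sided bounds on second derivatives of $\int_0^tv\,ds$, which come from differentiating its equation twice. With noise, that equation contains a stochastic integral which is only H\"older continuous. We replace these bounds, and the frequency formula, by one identity with an explicit test function and a pathwise estimate of the stochastic integral.
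\end{itemize}

\section{The stochastic one-phase Stefan problem}

\subsection{Problem formulation}
We work on the torus $\T^d$, $d\ge2$. Let $W$ be a cylindrical Wiener process on a separable Hilbert space $U$, defined on a filtered probability space that satisfies the usual conditions. The coefficients are maps $\mu:\T^d\times\R\to\R$ and $\sigma:\T^d\times\R\to U$, and $\sigma\,dW$ stands for $\langle\sigma,dW\rangle_U$. The initial temperature is $v_0\ge0$. We put $D_0=\{v_0>0\}$ and $\chi_0=\one_{D_0}$. The weak form of \eqref{eq:main} is the balance law for the enthalpy $v+\chi$, where $\chi$ is the liquid fraction.

\begin{defn}\label{df:weak}
A \emph{weak solution} is a pair $(v,\chi)$ of progressively measurable $L^2(\T^d)$-valued processes with $v\ge0$, $0\le\chi\le1$ and $\E\int_0^T\|v\|_{L^2}^2dt<\infty$ for all $T$, such that $(1-\chi)v=0$ and
\begin{equation}\label{eq:weak}
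v(t)+\chi(t)=v_0+\chi_0+\int_0^t[\Delta v+\mu(\cdot,v)]\,ds+\int_0^t\sigma(\cdot,v)\,dW
\end{equation}
in $H^{-2}(\T^d)$, for almost every $(\omega,t)$.
\end{defn}

For a continuous path $v$, the \emph{interface} $\Gamma$ is the boundary of $\{v>0\}$ in $(0,\infty)\times\T^d$. We write $x=(x',y)\in\R^{d-1}\times\R$ in local coordinates.

\begin{defn}\label{df:classical}
A point of $\Gamma$ is \emph{classical} if it has a space-time neighbourhood in which, after a rotation of space, $\{v>0\}=\{y>g(t,x')\}$ and the following holds. The function $g$ is $C^1$, and its $x'$-derivatives of all orders exist and are continuous. The gradient $\nabla v$ extends continuously from $\{v>0\}$ to $\Gamma$, does not vanish there, and
\begin{equation}\label{eq:stefan}
\partial_tg=-|\nabla v|\sqrt{1+|\nabla g|^2}.
\end{equation}
The remaining points of $\Gamma$ form the \emph{singular set} $\Sigma$, which is closed. Its section at time $t$ is denoted by $\Sigma_t$.
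\end{defn}

\subsection{Assumptions and main results}
The following assumptions are in force throughout.

\begin{ass}
The maps $\mu$ and $\sigma$ are smooth and vanish at $v=0$. The maps $\partial_v\mu$ and $\partial_v\sigma$ are bounded together with all their derivatives.
\end{ass}

\begin{ass}
The function $v_0$ is Lipschitz, and every point of $\partial D_0$ lies on the boundary of a ball contained in $D_0$.
\end{ass}

\begin{example}
Let $U=L^2(\T^d)$ and $\sigma(x,v)=\sigma_0(x,v)\zeta(x,\cdot)$ with a scalar function $\sigma_0$ and a smooth kernel $\zeta$. Then $\sigma\,dW$ is coloured noise of the form used in \cite{KRM}. The choice $\sigma_0=v$, $\mu=0$ gives the $d$-dimensional version of the model in \cite{KZS}.
\end{example}

\begin{thm}[Global solution]\label{thm:A}
There is a unique weak solution. Almost surely $v$ has a version which is continuous on $(0,\infty)\times\T^d$ and smooth in $x$ where it is positive, and $\chi=\one_{\{v>0\}}$ a.e. For $t>0$ the sets $\{v(t,\cdot)>0\}$ increase with $t$ and contain $\overline{D_0}$.
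\end{thm}

The main result concerns the interface. Parabolic dimension means Hausdorff dimension for the distance $|x-\bar x|+|t-\bar t|^{1/2}$.

\begin{thm}[Regularity of the interface]\label{thm:B}
Almost surely the following holds.
\begin{enumerate}[label=(\roman*)]
\item Every point of $\Gamma$ is classical, except those at which the ice has density zero in space. Near classical points $\partial_tg$ is H\"older continuous in time with every exponent below $1/2$.
\item $\Sigma$ has parabolic dimension at most $d-1$, and its projection to $\T^d$ is covered by countably many Lipschitz images of subsets of $\R^{d-1}$.
\item If $d\ge3$, then $\cH^{d-3}(\Sigma_t)=0$ for almost every $t$. If $d=2$, then $\cH^{1/2}(\{t:\Sigma_t\ne\emptyset\})=0$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $d\in\{2,3\}$. Almost surely there is an open set of times, of full measure in $(0,\infty)$, at which the interface is a (possibly empty) compact $C^\infty$ hypersurface and the Stefan condition holds at each of its points.
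\end{cor}

\begin{rmk}
If the ice disappears in finite time, the last points to melt are singular. When the data and coefficients depend on one coordinate only, these points fill a hyperplane. Hence $d-1$ cannot be lowered in (ii). For $d=3$ we do not obtain the bound $1/2$ of \cite{FRS} on the dimension of the singular times. We also leave open the two-phase problem, and whether $\Sigma_t$ is empty for almost every $t$ when $d\ge4$.
\end{rmk}

\subsection{Overview of the proof}
Following Duvaut \cite{Duv}, we integrate in time and set
\begin{equation}\label{eq:wM}
w(t,x)=\int_0^tv(s,x)\,ds,\qquad M(t,x)=\int_0^t\mu(x,v)\,ds+\int_0^t\sigma(x,v)\,dW.
\end{equation}
The proof has three steps.
\begin{itemize}
\item In Section~\ref{sec:stoch} we show that $w$ solves an obstacle problem with right-hand side $1-M$. We prove that $M$ is H\"older continuous and is controlled, path by path, by a power of $\int_0^tv^2ds$. All later arguments concern a single path.
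\item In Section~\ref{sec:reg} the results of Lindgren and Monneau \cite{LM13,LM15} split $\Gamma$ into regular and singular points. We show that regular points are classical.
\item In Section~\ref{sec:sing} we treat the points where two fronts collide. We show that such points at distance $r$ occur within time $Cr^2$ of each other, up to a countable decomposition. A covering argument then gives Theorem~\ref{thm:B}.
\end{itemize}

We write $\cL=\Delta-\partial_t$ and $Q_r(z)=(t-r^2,t]\times B_r(x)$ for $z=(t,x)$, with $Q_r=Q_r(0)$. When a base point has been moved to the origin, we put
\[
\rho(t,x)=\big(|x|^4+\min(t,0)^2\big)^{1/4}.
\]
For $t\le0$ this is comparable to the parabolic distance from the origin. The spaces $W^{2,1}_p$ and $C^{1+\alpha}$ are the parabolic Sobolev and H\"older spaces. Constants $c,C>0$ change from line to line and may depend on the path, unless they are said to be deterministic.

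\section{From the stochastic equation to an obstacle problem}\label{sec:stoch}

\subsection{Existence and uniqueness}
Fix $T>0$, and let $L$ be a Lipschitz constant of $\mu$ and $\sigma$ in $v$.

\begin{lem}\label{lem:stab}
Let $(v^i,\chi^i)$, $i=1,2$, satisfy Definition~\ref{df:weak}, except possibly for the condition $(1-\chi)v=0$. Then, with a deterministic constant,
\[
\E\int_0^T\|v^1-v^2\|_{L^2}^2\,dt\le C\sum_{i=1}^2\E\int_0^T\!\!\int(1-\chi^i)v^i\,dx\,dt .
\]
\end{lem}

\begin{proof}
Denote differences by hats and let $\hat e=\hat v+\hat\chi$. Put $\lambda=1+2L^2$, $R=(\lambda-\Delta)^{-1}$ and $\|f\|_*^2=\langle Rf,f\rangle$. We apply It\^o's formula \cite[Theorem 4.2.5]{PR} to $\|\hat e\|_*^2$. The It\^o correction is at most $\lambda^{-1}L^2\|\hat v\|_{L^2}^2\le\frac12\|\hat v\|_{L^2}^2$. Moreover
\[
\langle R\hat e,\Delta\hat v\rangle=-\|\hat v\|^2_{L^2}-\langle\hat\chi,\hat v\rangle+\lambda\langle R\hat e,\hat v\rangle
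\]
and $\|R\hat e\|_{L^2}\le\|\hat e\|_*$. By Young's inequality,
\[
\E\|\hat e(t)\|_*^2+\E\int_0^t\|\hat v\|_{L^2}^2\le C\int_0^t\E\|\hat e\|_*^2-2\E\int_0^t\langle\hat\chi,\hat v\rangle .
\]
Since $-\hat\chi\hat v\le(1-\chi^1)v^1+(1-\chi^2)v^2$, Gronwall's lemma gives the claim.
\end{proof}

This proves uniqueness. For existence, let $[v]=\min(v^+,1)$ and consider
\begin{equation}\label{eq:pen}
\begin{aligned}
dv^\eps&=[\Delta v^\eps-\partial_t\chi^\eps+\mu(\cdot,v^\eps)]\,dt+\sigma(\cdot,v^\eps)\,dW,\qquad v^\eps(0)=v_0,\\
\chi^\eps&=1-(1-\chi_0)\exp\Big(-\frac1\eps\int_0^t[v^\eps]\,ds\Big).
\end{aligned}
\end{equation}
The term $\partial_t\chi^\eps=\eps^{-1}[v^\eps](1-\chi^\eps)$ is nonnegative, bounded, and Lipschitz as a function of the path of $v^\eps$ in $L^2$. Picard iteration gives a unique solution, and the usual $H^1$ estimate shows that it belongs to $L^2(\Omega\times(0,T);H^2)$.

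Let $\bar v$ solve the first equation of \eqref{eq:pen} without the term $\partial_t\chi^\eps$. This is a semilinear equation with Lipschitz coefficients, so $\bar v$ is continuous and its supremum over $[0,T]\times\T^d$ has finite moments \cite{DPZ}. It\^o's formula for the squared $L^2$-norms of $(v^\eps)^-$ and $(v^\eps-\bar v)^+$ gives $0\le v^\eps\le\bar v$. Therefore
\[
\int_0^T(1-\chi^\eps)v^\eps\,dt\le(1+\sup\bar v)\,\eps\int_0^T\partial_t\chi^\eps\,dt\le(1+\sup\bar v)\,\eps .
\]
By Lemma~\ref{lem:stab}, $v^\eps$ converges in $L^2(\Omega\times(0,T)\times\T^d)$ to some $v$. By the equation, $\chi^\eps$ converges weakly to some $\chi$. Then $(1-\chi)v=0$, and $(v,\chi)$ is a weak solution.

The remaining assertions are almost sure statements about paths. On the event $\{\sup\bar v<K\}$, the solutions do not change if we modify $\mu$ and $\sigma$ for $|v|>K$. Renaming $K$, we may therefore assume that $\mu$ and $\sigma$ vanish for $|v|\ge K$ and that $K>\max v_0$. Then $0\le v^\eps\le K$.

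With the notation \eqref{eq:wM}, equation \eqref{eq:weak} reads
\begin{equation}\label{eq:int}
\cL w=\chi-\chi_0-v_0-M,\qquad w(0,\cdot)=0,
\end{equation}
and the same holds for the penalized quantities $w^\eps,\chi^\eps,M^\eps$. By the Burkholder--Davis--Gundy inequality, $M^\eps\to M$ in $L^p(\Omega\times(0,T)\times\T^d)$ for all $p<\infty$. Fix $p>d+2$ and a sequence $\eps\to0$ along which $v^\eps$ and $M^\eps$ converge in $L^p((0,T)\times\T^d)$ almost surely. By parabolic $L^p$ estimates $w^\eps$ is then bounded in $W^{2,1}_p$. Hence $w$ and $\nabla w$ are continuous and $w^\eps\to w$ uniformly. It follows from \eqref{eq:pen} that
\begin{equation}\label{eq:O}
\begin{gathered}
\chi^\eps\to1\quad\text{and}\quad\partial_t\chi^\eps\to0\quad\text{locally uniformly in}\\
O:=\{w>0\}\cup\big((0,T]\times D_0\big).
\end{gathered}
\end{equation}

\subsection{Removing the noise in the liquid}
We use a transformation of Doss--Sussmann type, as in \cite{BM}. Let $\Phi(t,x,\eta)$ solve
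\[
d\Phi=\mu(x,\Phi)\,dt+\sigma(x,\Phi)\,dW,\qquad\Phi(0,x,\eta)=\eta .
\]
By \cite[Section 4.6]{Kun}, $\Phi$ is almost surely smooth in $(x,\eta)$, and $\Phi_\eta>0$. All derivatives in $(x,\eta)$ are H\"older continuous in $t$ with every exponent below $1/2$. Also $\Phi(t,x,0)=0$, and $\Phi=\eta$ for $|\eta|\ge K$. Define $u$ by $v=\Phi(t,x,u)$, so that $cv\le u\le Cv$, and put
\[
N(t,x,\eta,p)=\frac{\Phi_{\eta\eta}|p|^2+2\nabla_x\Phi_\eta\cdot p+\Delta_x\Phi}{\Phi_\eta}.
\]
There is a random $\Lambda$, controlled by the $C^3$ norm of $\Phi-\eta$ and by $1/\Phi_\eta$, such that
\begin{equation}\label{eq:N}
|N(t,x,\eta,p)|\le\Lambda(|p|^2+|p|+|\eta|).
\end{equation}

We recall the interior regularity of scalar equations with quadratic growth \cite[Chapter V]{LSU}. If $f\in W^{2,1}_2(Q_1)$ is bounded and $|\cL f|\le\Lambda(1+|\nabla f|^2)$, then
\begin{equation}\label{eq:interior}
\|\nabla f\|_{L^\infty(Q_{1/2})}+\|f\|_{W^{2,1}_p(Q_{1/2})}\le C(d,p,\Lambda,\sup|f|).
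\end{equation}

\begin{lem}\label{lem:flow}
Almost surely $v$ has a version which vanishes outside $O$, is continuous and smooth in $x$ in $O$, and satisfies $w(t,x)=\int_0^tv(s,x)ds$ at every point. The function $u$ is a classical solution of
\begin{equation}\label{eq:u}
\partial_tu=\Delta u+N(t,x,u,\nabla u)\quad\text{in }O .
\end{equation}
For all cylinders in $(0,T]\times\T^d$ of small radius,
\begin{equation}\label{eq:mean}
\sup_{Q_{r/2}(z)}v\le C\fint_{Q_r(z)}v .
\end{equation}
\end{lem}

\begin{proof}
For almost every $x$ the process $v^\eps(\cdot,x)$ solves the equation of $\Phi$ with the additional drift $F=\Delta v^\eps-\partial_t\chi^\eps$. Let $u^\eps$ solve the ordinary differential equation $\partial_tu^\eps=F/\Phi_\eta(t,x,u^\eps)$ with $u^\eps(0)=v_0$. The It\^o--Wentzell formula and pathwise uniqueness give $v^\eps=\Phi(t,x,u^\eps)$. Thus $u^\eps\in W^{2,1}_2\cap L^\infty$ and
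\[
\partial_tu^\eps=\Delta u^\eps+N(t,x,u^\eps,\nabla u^\eps)-\partial_t\chi^\eps/\Phi_\eta .
\]
By \eqref{eq:O} and \eqref{eq:interior} we may pass to the limit in $O$. Schauder estimates show that $u$ is classical and smooth in $x$ there. Outside $O$ we have $w=0$, hence $v=0$ a.e., and we set $v=0$. For fixed $x$, the set $\{t:(t,x)\in O\}$ is empty or an interval ending at $T$, and $w$ vanishes at its left end. This gives the formula for $w$.

By \eqref{eq:N} and $\partial_t\chi^\eps\ge0$, the function $Y=e^{\Lambda u^\eps}-1$ satisfies
\begin{equation}\label{eq:sub}
\partial_tY\le\Delta Y+C|\nabla Y|+CY
\end{equation}
on all of $(0,T)\times\T^d$. The local maximum principle \cite[Chapter VI]{Lie} gives \eqref{eq:mean} for $v^\eps$, uniformly in $\eps$, and we pass to the limit.
\end{proof}

This version of $v$ is the left time derivative of $w$, so it is predictable. Hence \eqref{eq:wM} defines $M(\cdot,x)$ for each fixed $x$.

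\subsection{The accumulated noise}
We have no H\"older estimate for $v$ across the interface. The next proof uses instead that $\int v^2dt$ is small wherever $w$ is small.

\begin{lem}\label{lem:M}
Almost surely $M$ has a H\"older continuous version, and
\begin{equation}\label{eq:M}
|M(t,x)|\le C\Big(\int_0^tv(s,x)^2ds\Big)^{4/9}\le Cw(t,x)^{4/9}\qquad\text{on }[0,T]\times\T^d .
\end{equation}
\end{lem}

\begin{proof}
Let $\tau\le T$ be the first time at which $\|\nabla w\|_\infty+\|\Phi-\eta\|_{C^3}+\|1/\Phi_\eta\|_\infty$ reaches a level $n$. Almost surely $\tau=T$ for large $n$, so it suffices to argue on $[0,\tau]$. There the constants in the next paragraph are deterministic.

If $w(z)\ge\delta$ with $\delta\le1$, then $Q_{c\delta}(z)\subset O$, because $w$ is Lipschitz. Rescaling \eqref{eq:interior} gives $|\nabla v(z)|\le C/\delta$. Let $\ell=|x-\bar x|$ be small, put $\delta=\ell^{2/3}$, and split $[0,\tau]$ at the first time when $w(\cdot,x)=2\delta$. Before this time, the time integrals of $v^2$ at $x$ and at $\bar x$ are at most $C\delta$, since $\int v^2\le Kw$. Afterwards $w\ge\delta$ on the segment from $x$ to $\bar x$, so $|v(t,x)-v(t,\bar x)|\le C\ell/\delta$. Hence
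\begin{equation}\label{eq:L2}
\int_0^\tau|v(s,x)-v(s,\bar x)|^2ds\le C|x-\bar x|^{2/3}.
\end{equation}
By the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion, both integrals in $M$ are H\"older continuous in $(t,x)$, with exponent $1/4$.

Put $I(t,x)=\int_0^tv^2ds$. The drift part of $M$ is bounded by $CI^{1/2}$. The martingale part $M'$ has quadratic variation at most $L^2I$. For fixed $x$ and $j\in\N$, the exponential martingale inequality gives
\[
\mathbb P\big(\exists\,t\le\tau:\ |M'(t,x)|\ge2^{-4j/9},\ I(t,x)\le2^{1-j}\big)\le2\exp(-c2^{j/9}).
\]
Sum over the points of a grid of mesh $2^{-4j}$ and apply the Borel--Cantelli lemma. Almost surely, for large $j$, none of these events occurs. Now let $I(t,x)\le2^{-j}$ with $j$ large and $x$ arbitrary. By \eqref{eq:L2}, $I\le2^{1-j}$ at the nearest grid point. Therefore $|M'(t,x)|\le2^{-4j/9}+C2^{-j}$. Since $M'$ is bounded, \eqref{eq:M} follows.
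\end{proof}

\begin{prop}\label{prop:obst}
Almost surely $O=\{v>0\}=\{w>0\}$ for $t>0$, and $\chi=\one_O$ a.e. In particular
\begin{equation}\label{eq:obst}
\cL w=(1-M)\one_{\{w>0\}}\qquad\text{for }x\notin\overline{D_0}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:O}, $\chi=1$ in $O$. Suppose that $v(t,x)=0$ at a point of $O$. In view of \eqref{eq:N}, the strong maximum principle applies to \eqref{eq:u}. It gives $v(s,x)=0$ for all $s\le t$, so $w(t,x)=0$ and $x\in D_0$. Applying it again, $v=0$ on $(0,t)\times B$ for a ball $B\subset D_0$. There $w=M=0$, and \eqref{eq:int} yields $v_0=0$ on $B$, a contradiction. Thus $v>0$ in $O$, and then also $w>0$ in $O$.

Almost everywhere outside $O$ we have $\cL w=0$, $v_0=\chi_0=0$ and, by \eqref{eq:M}, $M=0$. So \eqref{eq:int} gives $\chi=0$ there.
\end{proof}

\section{The interface near regular points}\label{sec:reg}

From now on we fix a path for which the conclusions of Section~\ref{sec:stoch} hold, and work in $0<t<T$. We call $\{w=0\}$ the \emph{ice}. It decreases in time. Until the continuity of $v$ is proved, $\Gamma$ denotes the boundary of $\{w>0\}=\{v>0\}$.

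\subsection{Preliminaries}
We begin with two lower bounds for the temperature. A base point with time coordinate in $(0,T)$ has been moved to the origin. In (b), $\tilde x\in\R^2$ denotes the last two coordinates of $x$.

\begin{lem}\label{lem:barrier}
\begin{enumerate}[label=(\alph*)]
\item Let $0<\alpha<1$, and suppose that $v>0$ on $\{y>C_0\rho^{1+\alpha}\}$ near the origin. Then $v\ge cy$ on $\{y\ge8C_0\rho^{1+\alpha}\}$ near the origin.
\item Suppose that for every $\eps>0$ we have $v>0$ on $\{|\tilde x|>\eps\rho\}$ near the origin. Then $v\ge c|\tilde x|^{1/2}$ on $\{|\tilde x|\ge\rho/16\}$ near the origin.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\nabla\rho^\gamma|\le C\rho^{\gamma-1}$ and $|\cL\rho^\gamma|\le C\rho^{\gamma-2}$. In the two cases take
\begin{align*}
\phi&=y+Ay^{1+\alpha}-4C_0\rho^{1+\alpha},&S&=\{y\ge2C_0\rho^{1+\alpha}\},\\
\phi&=|\tilde x|^{1/2}-B\rho^{1/2},&S&=\{|\tilde x|\ge B^2\rho\},
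\end{align*}
and intersect $S$ with $\{0<\rho\le r_0,\ t\le r_0^2\}$. For large $A$ and small $B\le1/8$ we get $\cL\phi\ge y^{\alpha-1}$ and $\cL\phi\ge\frac18|\tilde x|^{-3/2}$, respectively. If $r_0$ is small, it follows that $\cL\phi>\Lambda(|\nabla\phi|^2+|\nabla\phi|+|\phi|)$ in $S$. Also $\phi\le0$ where the inequality defining $S$ is an equality, and $\phi\to0$ as $\rho\to0$.

The set $S\cap\{\rho=r_0\}$ is a compact subset of $O$, so $u\ge c\phi$ on it for some $c\le1$. At a positive maximum of $c\phi-u$ we would have $\nabla u=c\nabla\phi$, $u<c\phi$ and $\cL u\ge c\cL\phi$. This contradicts \eqref{eq:N} and \eqref{eq:u}. Hence $u\ge c\phi$ in $S$, which gives both claims.
\end{proof}

Let $x_0\in\partial D_0$ and $t_0>0$. Part (a), applied to the interior ball at $x_0$, shows that $w(t,\cdot)$ grows linearly along the inner normal at $x_0$ for $t$ slightly larger than $t_0$. Since $w(t,\cdot)$ is nonnegative and $C^1$, this forces $w(t,x_0)>0$. Thus $\overline{D_0}\subset\{w(t,\cdot)>0\}$ for all $t>0$, and \eqref{eq:obst} holds near every point of $\Gamma$.

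We can now apply the following known facts. Put $w_{z,r}(t,x)=r^{-2}w(z+(r^2t,rx))$ for $t\le0$.

\begin{thm}[Lindgren and Monneau]\label{thm:LM}
Let $w\ge0$ be a $W^{2,1}_p$ solution of $\cL w=f\one_{\{w>0\}}$ in an open set, where $p>d+2$ and $f$ is H\"older continuous and equal to $1$ on $\{w=0\}$. Let $\Gamma=\partial\{w>0\}$.
\begin{enumerate}[label=(\alph*)]
\item For small $r$ we have $cr^2\le\sup_{Q_r(z)}w\le Cr^2$, locally uniformly in $z\in\Gamma$.
\item Every $z\in\Gamma$ is \emph{regular} or \emph{singular}. At a regular point, all locally uniform limits of $w_{z,r}$ as $r\to0$ have the form $\frac12(x\cdot e)_+^2$ with $|e|=1$. At a singular point, $w_{z,r}$ converges to a polynomial $\frac12x\cdot Ax+bt$ with $A\ge0$, $b\le0$ and $\operatorname{tr}A-b=1$.
\item Near a regular point, $\Gamma$ is a graph $y=g(t,x')$ in suitable coordinates, with $g$ of class $C^1$ for the parabolic distance.
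\item Locally in $z\in\Gamma$ there are $\alpha,\eps_0>0$ with the following property. If $r_1$ is small and $\inf_e\sup_{Q_1}|w_{z,r}-\frac12(x\cdot e)^2_+|\le\eps_0$ for all $r\le r_1$, then for some unit vector $e(z)$
\begin{equation}\label{eq:regexp}
\big|w(z+\cdot)-\tfrac12(x\cdot e(z))_+^2\big|\le C\rho^{2+\alpha}\quad\text{in }Q_{r_1},
\end{equation}
where $C$ depends on $r_1$ but not on $z$.
\end{enumerate}
\end{thm}

For (a)--(c) see \cite[Theorems 1.2 and 1.7, Sections 2--4]{LM15}, which use the classification of blow-ups in \cite{CPS}. Part (d) is \cite[Theorem 1.7]{LM13}. There the error is measured by $L^p$ averages. The uniform bound follows because $\cL|w-P|\ge-|f-1|$ for $P=\frac12(x\cdot e)_+^2$.

In our case $\partial_tw\ge0$, so $b=0$ in (b), and all blow-ups are independent of time. By (a), the ice has density $1/2$ in space at regular points and density zero at singular points.

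\begin{proof}[Proof of Theorem~\ref{thm:A}]
Only the continuity of $v$ at points $z_0=(t_0,x_0)\in\Gamma$ remains. Let $0<\theta<1/8$. Since blow-ups are independent of time,
\[
\fint_{Q_r(t_0+\theta r^2,x_0)}v\le K\theta+r^{-2}\sup_{B_r(x_0)}\big(w(t_0,\cdot)-w(t_0-r^2,\cdot)\big)=K\theta+o(1).
\]
The cylinder $Q_{r/2}(t_0+\theta r^2,x_0)$ is a neighbourhood of $z_0$. By \eqref{eq:mean}, $\limsup_{z\to z_0}v\le C\theta$, and $\theta$ was arbitrary.
\end{proof}

\subsection{The Stefan condition}

\begin{prop}\label{prop:stefan}
Near a regular point $z_0$ we have $\{v>0\}=\{y>g\}$, where $g\in C^1\cap C^{1+\alpha}$ for some $\alpha>0$. The function $u$ is $C^{1+\alpha}$ up to $\Gamma$, $\nabla v\ne0$ on $\Gamma$, and \eqref{eq:stefan} holds.
\end{prop}

\begin{proof}
Choose coordinates in Theorem~\ref{thm:LM}(c) with $\nabla g=0$ at $z_0$. By (a) and (b), exactly one side of the graph is liquid, say $\{y>g\}$. Let $z_j\in\Gamma$ tend to $z_0$ and let $r_j\to0$. By (a) and $L^p$ estimates, a subsequence of $w_{z_j,r_j}$ converges. The limit is $C^1$ in space, and it is independent of time because $v$ is continuous and vanishes at $z_0$. It is zero in $\{y<0\}$ and has Laplacian $1$ in $\{y>0\}$, so it equals $\frac12y_+^2$. Hence the hypothesis of (d) holds, with one $r_1$, at all $z\in\Gamma$ near $z_0$.

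By \eqref{eq:regexp} and the lower bound in (a), the part of $\Gamma-z$ in $\{t\le0\}$ lies in $\{|x\cdot e(z)|\le C\rho^{1+\alpha/2}\}$ near the origin. This is uniform in $z$. After renaming $\alpha$ we get $g\in C^{1+\alpha}$, and $e(z)$ is the inner spatial normal.

We now use the boundary $C^{1+\alpha}$ estimate for linear equations in $C^{1+\alpha}$ domains \cite[Chapters IV and VI]{Lie}. The function $e^{\Lambda u}-1$ satisfies \eqref{eq:sub} in the liquid and vanishes continuously on $\Gamma$. Comparison with the solution of a linear equation with bounded coefficients gives $u\le C(y-g)$. Rescaling \eqref{eq:interior} then shows that $\nabla u$ is bounded. So $\cL u$ is bounded, and $u$ is $C^{1+\alpha}$ up to $\Gamma$. Lemma~\ref{lem:barrier}(a) gives $\nabla v\ne0$ on $\Gamma$.

Let $z_1=(t_1,x_1)\in\Gamma$ be near $z_0$. We have $w(t,x_1)>0$ for $t>t_1$. Otherwise $x_1$ would stay on the interface during $[t_1,t]$, and $w(t,\cdot)$ would grow linearly away from its zero $x_1$. Put $n=(1+|\nabla g|^2)^{-1/2}$ at $z_1$. As $(t,x)\to z_1$ in the liquid, \eqref{eq:regexp} and the continuity of $\nabla v$ give
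\[
\sqrt{2w}=(n+o(1))(y-g),\qquad v=(n|\nabla v(z_1)|+o(1))(y-g).
\]
Therefore $\partial_t\sqrt{2w(t,x_1)}=v/\sqrt{2w}\to|\nabla v(z_1)|$ as $t\downarrow t_1$. Integrating,
\[
n\big(g(t_1,x_1')-g(t,x_1')\big)=(|\nabla v(z_1)|+o(1))(t-t_1).
\]
This is \eqref{eq:stefan} for the right derivative. That derivative is continuous, so $g\in C^1$.
\end{proof}

\subsection{Smoothness in space}
As in \cite{KN} we use a hodograph transform. Since the coefficients are rough in time, we differentiate only in the tangential space variables.

\begin{prop}\label{prop:smooth}
Every regular point is classical. Near it, $\partial_tg$ is H\"older continuous in time with every exponent below $1/2$.
\end{prop}

\begin{proof}
We may assume $\alpha\le1/2$ in Proposition~\ref{prop:stefan}.

\emph{Step 1: normalization.} On $\Gamma$ we have $|\nabla v|=a|\nabla u|$ with $a(t,x)=\Phi_\eta(t,x,0)$. We first remove this rough factor from the Stefan condition. Let $\varrho\in C_c^\infty(0,1)$ have integral one. For small $\eta\ge0$ put
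\[
\Upsilon(t,x,\eta)=\eta\int_0^1\frac{\varrho(s)\,ds}{a(t-\eta^{3/2}s,x)} .
\]
The function $1/a$ and its $x$-derivatives are $\frac49$-H\"older in time. The standard bounds for mollifiers therefore give
\[
\Upsilon_t=O(\eta^{1/6}),\qquad\Upsilon_\eta-1/a=O(\eta^{2/3}),\qquad\Upsilon_{\eta\eta}=O(\eta^{-1/3}),
\]
and the same bounds hold for all $x$-derivatives of these quantities. Define $\tilde u$ by $u=\Upsilon(t,x,\tilde u)$. Then $\tilde u$ is $C^{1+\alpha}$ up to $\Gamma$, and $|\nabla\tilde u|=|\nabla v|$ on $\Gamma$. In the liquid,
\[
\partial_t\tilde u=\Delta\tilde u+\tilde N(t,x,\tilde u,\nabla\tilde u).
\]
Here $\tilde N(t,x,\eta,p)$ is smooth in $(x,p)$. For bounded $p$, it and each of its derivatives in $(x,p)$ are $O(\eta^{-1/3})$.

\emph{Step 2: hodograph transform.} Define $H(t,x',\eta)$ by $\tilde u(t,x',H)=\eta$, on a small box in $\{\eta\ge0\}$. Then $H\in C^{1+\alpha}$, $H_\eta\ge c$, and $H=g$ at $\eta=0$. Let $\nabla$ now act on $(x',\eta)$, and put
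\[
\bF(p)=\Big(p',\,-\frac{1+|p'|^2}{p_d}\Big),\qquad\mathcal N=-H_\eta\tilde N .
\]
The chain rule and \eqref{eq:stefan} give
\[
\partial_tH=\operatorname{div}\bF(\nabla H)+\mathcal N\quad(\eta>0),\qquad\partial_tH=\bF_d(\nabla H)\quad(\eta=0).
\]
Write $[f,\varphi]=\int_{\eta>0}f\varphi+\int_{\eta=0}f\varphi$. The boundary terms cancel upon integration by parts, so for test functions $\varphi$ that need not vanish at $\eta=0$,
\begin{equation}\label{eq:hod}
\frac d{dt}[H,\varphi]+\int\bF(\nabla H)\cdot\nabla\varphi=\int\mathcal N\varphi .
\end{equation}
The equation is parabolic on $\{p_d>0\}$, because
\[
\xi\cdot D\bF(p)\xi=|\xi'-p'\xi_d/p_d|^2+\xi_d^2/p_d^2 .
\]

\emph{Step 3: iteration.} Suppose that for some $s>0$ we have $\zeta\nabla H\in L^2_{t,\eta}H^s_{x'}$ for all smooth cut-offs $\zeta$ in the box. The cut-offs need not vanish at $\eta=0$. This is true for $s=\alpha/2$. We show that it remains true with $s+\alpha/2$ in place of $s$.

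Take a second cut-off $0\le\zeta_1\le1$, equal to one on the support of $\zeta$. Then $P=\zeta_1\nabla H+(1-\zeta_1)e_d$ takes values in a compact subset of $\{p_d>0\}$. Let $\Delta_j$, $j\ge1$, be the Littlewood--Paley blocks in $x'$. Bony's paralinearization theorem and the usual commutator bound \cite[Sections 2.8 and 2.10]{BCD} give, for fixed $(t,\eta)$,
\[
\|\Delta_j(\zeta\bF(P))-D\bF(P)\Delta_j(\zeta P)\|_{L^2}\le C2^{-j(s+\alpha)}(1+\|P-e_d\|_{H^s}),
\]
where $C$ depends on the $C^\alpha$ norm of $P$. Put $\phi_j=\Delta_j(\zeta H)$. Since $\zeta P=\nabla(\zeta H)-H\nabla\zeta$ and $H\nabla\zeta\in L^2_{t,\eta}H^{s+1}_{x'}$, we obtain
\[
\Delta_j(\zeta\bF(\nabla H))=D\bF(P)\nabla\phi_j+R_j,\qquad\|R_j\|_{L^2_{t,x',\eta}}\le C2^{-j(s+\alpha)}.
\]
Localize \eqref{eq:hod} with $\zeta$, apply $\Delta_j$, and test with $\phi_j$. This is justified by Lions' lemma for the scalar product $[\cdot,\cdot]$, and gives
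\begin{multline*}
\frac12\frac d{dt}[\phi_j,\phi_j]+\int(D\bF(P)\nabla\phi_j+R_j)\cdot\nabla\phi_j\\
=[\Delta_j(\zeta_tH),\phi_j]+\int\Delta_j\big(\zeta\mathcal N-\bF(\nabla H)\cdot\nabla\zeta\big)\phi_j .
\end{multline*}
By the composition estimate in $H^s\cap L^\infty$, and because $\eta^{-1/3}$ is square integrable, $\zeta\mathcal N-\bF(\nabla H)\cdot\nabla\zeta$ belongs to $L^2_tL^1_\eta H^s_{x'}$. So does $\zeta_tH$, and its trace at $\eta=0$ is in $L^2_tH^s_{x'}$. On the other hand,
\[
\sup_\eta\|\phi_j\|^2_{L^2_{x'}}\le2\|\phi_j\|_{L^2_{x',\eta}}\|\partial_\eta\phi_j\|_{L^2_{x',\eta}}\le C2^{-j}\|\nabla\phi_j\|^2_{L^2_{x',\eta}} .
\]
So the time integral of the right-hand side is at most $C2^{-j(s+1/2)}\|\nabla\phi_j\|_{L^2_{t,x',\eta}}$. Parabolicity yields
\[
\sup_t[\phi_j,\phi_j]+\|\nabla\phi_j\|^2_{L^2_{t,x',\eta}}\le C2^{-2j(s+\alpha)}.
\]
This completes the induction step. The boundary part of $[\phi_j,\phi_j]$ shows that $g$ is locally in $L^\infty_tH^s_{x'}$ for every $s$. As $g$ is continuous, so are all its $x'$-derivatives.

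Finally, $g$ is now in $C^{1+\alpha}$ for every $\alpha<1$. By the linear boundary estimate the same is true of $u$. The last claim follows from \eqref{eq:stefan}.
\end{proof}

Singular points are not classical, since the ice has density zero there. Hence $\Sigma$ is the set of singular points of Theorem~\ref{thm:LM}, and Theorem~\ref{thm:B}(i) is proved.

\section{The singular set}\label{sec:sing}

The difficult singular points are those where the matrix $A$ has rank one. We call them \emph{collision points}. In the next two subsections the origin is such a point, the blow-up is $\frac12y^2$, and $t\le0$. Put
\[
h=w-\tfrac12y^2,\qquad F=-\cL h=\one_{\{w=0\}}+M .
\]
Then $h=o(\rho^2)$, and $h\ge0$ on the hyperplane $\{y=0\}$.

\subsection{The volume of ice at a collision point}
Franceschini and Savin \cite{FS} excluded frequencies between $2$ and $3$ in the thin obstacle problem by testing against a special solution. Colombo \cite{Col} proved the parabolic analogue. Their results concern homogeneous solutions. We exploit the same sign mechanism with a non-homogeneous test function, which applies directly to $w$ and tolerates the error $M$. For $s\ge0$ and $\kappa>0$ put
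\[
\gamma(s)=e^{-s^2/4},\qquad\psi(s,\kappa)=\kappa\int_0^\infty e^{-\kappa\xi}\gamma'''(s+\xi)\,d\xi,\qquad m(\kappa)=\frac\kappa{1+\kappa}.
\]

\begin{lem}\label{lem:psi}
We have $|\psi(s,\kappa)|\le Cm(\kappa)e^{-s^2/8}$ and $\partial_s\psi(0,\kappa)>0$. There is $s_0\in(0,1)$ such that
\[
\psi(s,\kappa)\ge c\,m(\kappa)\max\{s,(1+\kappa)^{-1}\}\qquad\text{for }0\le s\le s_0 .
\]
All constants are absolute.
\end{lem}

\begin{proof}
The upper bound holds for $\psi$ and for $\partial_s^2\psi$, because the derivatives of $\gamma$ at $s+\xi$ are bounded by $Ce^{-s^2/8}e^{-\xi^2/8}$. Since $4\gamma'''=(\xi^2\gamma)'+\xi\gamma$, integration by parts gives
\[
\psi(0,\kappa)=\frac\kappa4\int_0^\infty e^{-\kappa\xi}(\kappa\xi^2+\xi)\gamma(\xi)\,d\xi\ge\frac{c\,m(\kappa)}{1+\kappa}.
\]
Since $\gamma'''(0)=0$, another integration by parts gives $\partial_s\psi(0,\kappa)=\kappa\psi(0,\kappa)$. By Taylor's formula,
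\[
\psi(s,\kappa)\ge m(\kappa)\Big(c\,\frac{1+\kappa s}{1+\kappa}-Cs^2\Big).
\]
For $s\le1$ the fraction is at least $\max\{s,(1+\kappa)^{-1}\}$, and the claim follows.
\end{proof}

\begin{prop}\label{prop:ice}
Suppose that $|M|\le C\rho^\beta$ near the origin, where $\beta>0$ and $\beta\ne1$. Then $\fint_{Q_r}|F|\le Cr^{\min(\beta,1)}$ for small $r$.
\end{prop}

\begin{proof}
Write $\tau=-t$. Let $\eps\le s_0/2$ be a small dimensional constant, fixed below. Since $h=o(\rho^2)$, there is $R>0$ such that the ice in $Q_{2R}$ satisfies
\begin{equation}\label{eq:thin}
|y|\le\eps(|x'|+\sqrt\tau).
\end{equation}
Take a cut-off $\zeta\ge0$ supported in $Q_{2R}$ and equal to one on $Q_R$. Put $\tilde h=\zeta h$ and $\tilde F=-\cL\tilde h$. The function $\tilde F$ is bounded and equals $F$ in $Q_R$.

Let $G(\tau,x)=\tau^{-d/2}e^{-|x|^2/4\tau}$. For $k\ge1$ define
\begin{align*}
Z(\tau,x)&=k\int_0^\infty e^{-k\xi}(\partial_y^3G)(\tau,x',|y|+\xi)\,d\xi\\
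&=\tau^{-(d+3)/2}e^{-|x'|^2/4\tau}\,\psi\big(|y|/\sqrt\tau,\,k\sqrt\tau\big).
\end{align*}
Off the hyperplane $\partial_\tau Z=\Delta Z$. On it, $\partial_yZ(\tau,x',0+)>0$ by Lemma~\ref{lem:psi}. Since $\tilde h\ge0$ there,
\[
\frac d{dt}\int\tilde hZ\,dx=\int\tilde FZ\,dx+2\int_{y=0}\tilde h\,\partial_yZ(\tau,x',0+)\,dx'\ge\int\tilde FZ\,dx .
\]
We have $|Z|\le Ck\tau^{-(d+2)/2}e^{-|x|^2/8\tau}$ and $\tilde h=o(\rho^2)$. So $\int\tilde hZ\,dx\to0$ as $\tau\to0$, for fixed $k$. Consequently
\begin{equation}\label{eq:key}
\limsup_{\delta\to0}\iint_{\tau>\delta}\tilde FZ\le0 .
\end{equation}

We now estimate the parts of this integral, uniformly in $k$ and $\delta$. Outside $Q_{R/2}$ the function $Z$ is bounded, so this region contributes at most $C$ to any of the integrals below. Next,
\begin{equation}\label{eq:MZ}
\iint_{Q_R}|M||Z|\le C\int_0^{R^2}\tau^{(\beta-3)/2}m(k\sqrt\tau)\,d\tau\le Ck^{1-\min(\beta,1)} .
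\end{equation}
Split the ice in $Q_R\cap\{\tau>\delta\}$ into the set $A^+$ where $|y|\le s_0\sqrt\tau$ and the remainder $A^-$. On $A^+$ we have $Z>0$. We claim that
\begin{equation}\label{eq:absorb}
\iint_{A^-\cap\{|x|\le R/2\}}|Z|\le\frac12\iint_{A^+}Z .
\end{equation}

Fix $x$ with $|x|\le R/2$ such that the time line through $x$ meets $A^-$. By \eqref{eq:thin}, $|y|\le2\eps|x'|$. The points of $A^-$ on this line satisfy $\tau<y^2/s_0^2\le|x'|^2$, so they contribute at most
\[
Cm(k|x'|)\,|x'|^{-d-3}y^2
\]
to the left side of \eqref{eq:absorb}. Because the ice decreases in time, the line lies in $A^+$ for $|x'|^2\le\tau\le2|x'|^2$. By Lemma~\ref{lem:psi}, this segment contributes at least
\[
c\,m(k|x'|)\,|x'|^{-d-2}|y|
\]
to $\iint_{A^+}Z$. The ratio of the two quantities is at most $C\eps$. Choosing $\eps$ small and integrating in $x$ gives \eqref{eq:absorb}.

By \eqref{eq:key}--\eqref{eq:absorb}, $\iint_{A^+}Z\le Ck^{1-\min(\beta,1)}$ for small $\delta$. Take $k=1/r$. The ice in $\{r^2<\tau<2r^2,\ |x|<r\}$ lies in $A^+$ by \eqref{eq:thin}, and $Z\ge cr^{-d-3}$ on it. Its volume is therefore at most $Cr^{d+2+\min(\beta,1)}$. The ice in $Q_r$ has no larger volume, again by monotonicity in time.
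\end{proof}

\subsection{A cubic estimate at collision points}
We first turn the volume bound into an expansion of $h$.

\begin{lem}\label{lem:exp}
Suppose that $\fint_{Q_r}|F|\le Cr^\beta$ for small $r$, where $0<\beta\le1$. Let $\mathcal G$ be the heat kernel and $J_r=\mathcal G*(F\one_{Q_{4r}})$. Then for small $r$
\begin{equation}\label{eq:exp}
h=P_r+J_r+O(r^{2+\beta})\quad\text{in }Q_{2r}.
\end{equation}
Here $P_r$ is a caloric polynomial, parabolically homogeneous of degree three. Its coefficients are $O(r^{\beta-1})$ if $\beta<1$, and $O(|\log r|)$ if $\beta=1$.
\end{lem}

\begin{proof}
With $\tilde h$ and $\tilde F$ as above, $\tilde h=\mathcal G*\tilde F$. So $q_r=\tilde h-J_r$ is caloric in $Q_{4r}$. Let $\partial^j$ be a derivative of parabolic order $j$. For $z\in Q_{2r}$ and $\bar z\notin Q_{4r}$ we have $|\partial^j\mathcal G(z-\bar z)|\le C\rho(\bar z)^{-d-j}$. The integral of $\rho^{-d-j}|\tilde F|$ over a dyadic shell of radius $\ell$ is at most $C\ell^{2+\beta-j}$.

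Summing over $\ell\ge r$ gives $|\partial^jq_r|\le Cr^{2+\beta-j}$ in $Q_{2r}$ for $j\ge4$, and the stated bounds for $j=3$. For $j\le2$, summing over $\ell\le r$ shows that $\partial^jq_r(0)$ is within $Cr^{2+\beta-j}$ of a number that does not depend on $r$. Taylor's formula gives \eqref{eq:exp} with an additional fixed polynomial of parabolic degree at most two. This polynomial is zero, because $h=o(\rho^2)$ and $\fint_{Q_{2r}}|J_r|\le Cr^{2+\beta}$.
\end{proof}

At first, \eqref{eq:M} only gives $|M|\le C\rho^{8/9}$, whereas we need an exponent larger than one. The gain comes from showing that points near the origin have melted only recently, so that little noise has accumulated there.

\begin{lem}\label{lem:gain}
Near the origin, $|M|\le C\rho^{16/15}$ for $t\le0$. Moreover,
\begin{equation}\label{eq:hopf}
v\ge c|y|\quad\text{on }\{|y|\ge C\rho^{7/5}\}
\end{equation}
near the origin, for both signs of $t$.
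\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:ice} and Lemma~\ref{lem:exp} with $\beta=4/5$. They give $\fint_{Q_{2r}}|h|\le Cr^{14/5}$. Since $h\le0$ on the ice, Kato's inequality yields $\cL|h|\ge-|M|$. By the local maximum principle and \eqref{eq:mean},
\begin{equation}\label{eq:first}
|h|\le C\rho^{14/5},\qquad v\le C\rho^{4/5}\qquad(t\le0).
\end{equation}
So the ice lies in $\{|y|\le C\rho^{7/5}\}$, and by monotonicity this remains true for $t>0$. Lemma~\ref{lem:barrier}(a), applied on both sides, gives \eqref{eq:hopf}.

We claim that, near the origin,
\begin{equation}\label{eq:past}
w(t,x)=0\quad\text{if }t\le-C|x| .
\end{equation}
Let $\ell$ be small. Put $\theta=\ell^{3/2}$, $\lambda=\eps\ell^{1/2}$ and $a=(12d)^{-1/2}$, with $\eps$ to be chosen. Fix $\bar x=(\bar x',\bar y)$ with $|\bar x|\le a\lambda\ell=a\eps\theta$. On
\[
\mathcal Q=\{-\ell^2<t\le0,\ |x'-\bar x'|<\ell,\ |y|<a\ell\}
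\]
we compare $\hat w(t,x)=w(t-\theta,x)$ with
\[
\phi=\frac{1-\lambda}2(y-\bar y)^2+\frac\lambda{4d}\big(|x'-\bar x'|^2-t\big)\ge0 .
\]
In $\mathcal Q$ we have $\hat w\le w\le\frac12y^2+C\ell^{14/5}$. Where $\hat w>0$, \eqref{eq:M} therefore gives
\[
\cL(\hat w-\phi)\ge\lambda/2-C\ell^{8/9}>0 .
\]
Also
\[
\tfrac12y^2-\tfrac{1-\lambda}2(y-\bar y)^2\le\tfrac32a^2\lambda\ell^2=\frac{\eps\ell^{5/2}}{8d}.
\]
Where $|x'-\bar x'|=\ell$ or $t=-\ell^2$, the second term of $\phi$ is at least $\eps\ell^{5/2}/(4d)$. So $\hat w<\phi$ there for small $\ell$. Where $|y|=a\ell$, the bound \eqref{eq:hopf} applies during the whole interval $[t-\theta,t]$, because $\rho^{7/5}\le C\ell^{21/20}$ on it. Hence $\hat w\le w-c\ell^{5/2}$ on these faces. If $\eps$ is small, $\hat w<\phi$ there as well.

By the maximum principle, $\hat w\le\phi$ in $\mathcal Q$. At $(0,\bar x)$ this says $w(-\theta,\bar x)=0$, which proves \eqref{eq:past}.

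Now let $(t,x)\in Q_r$. By \eqref{eq:past}, $v(\cdot,x)$ vanishes before time $-Cr$. By \eqref{eq:first}, it is at most $Cr^{2/5}$ from then until time $0$. So the integral of $v^2$ in \eqref{eq:M} is at most $Cr^{2/5}w(t,x)\le Cr^{12/5}$. Thus $|M|\le Cr^{16/15}$.
\end{proof}

\begin{prop}\label{prop:cubic}
For every small $r$ there is a polynomial $q$ with $\cL q=1$ such that $q\ge-Cr^3$ and $w\ge q-Cr^3$ in $Q_{2r}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:gain} and Proposition~\ref{prop:ice}, Lemma~\ref{lem:exp} applies with $\beta=1$. Put $q=\frac12y^2+P_r$. Since $F\ge M\ge-Cr$ in $Q_{4r}$, we have $J_r\ge-Cr^3$. So \eqref{eq:exp} gives $w\ge q-Cr^3$.

Let $\Pi=Q_{2r}\cap\{y=0\}$. The integral of $\mathcal G(t,\cdot)$ over any hyperplane is at most $(4\pi t)^{-1/2}$. Hence
\[
\int_\Pi|J_r|\le Cr\|F\|_{L^1(Q_{4r})}\le Cr^{d+4},
\]
that is, $\fint_\Pi|J_r|\le Cr^3$. As $h\ge0$ on $\Pi$, \eqref{eq:exp} gives $\fint_\Pi P_r^-\le Cr^3$. The restriction of $P_r$ to $\{y=0\}$ is odd in $x'$, so $\fint_\Pi|P_r|=2\fint_\Pi P_r^-$. By equivalence of norms on polynomials, $|P_r|\le Cr^3$ on $\Pi$. Therefore, in $Q_{2r}$,
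\[
q\ge\tfrac12y^2-Cr^3-C|y|r^2|\log r|\ge-Cr^3 .\qedhere
\]
\end{proof}

\subsection{Melting after a singular time}
The next lemma is a version of the cleaning arguments in \cite{FRS}.

\begin{lem}\label{lem:clean}
There is a dimensional constant $C_d$ with the following property. Let $z_0=(t_0,x_0)$, $\theta\ge0$, $\delta>0$ and $|e|=1$, and let $r$ be small. Suppose that
\begin{enumerate}[label=(\alph*)]
\item $|M|\le\delta/r^2$ in $Q_{2r}(t_0+\theta,x_0)$;
\item there is a polynomial $q$ with $\cL q=1$, $q\ge-\delta$ and $w\ge q-\delta$ in $Q_{2r}(z_0)$;
\item $w(t_0-4r^2+\theta,\cdot)\ge w(t_0-4r^2,\cdot)+C_d\delta$ in $B_{r/4}(x_0+re)$.
\end{enumerate}
Then $w(t_0+\theta,\cdot)>0$ in $\overline{B_r(x_0)}$.
\end{lem}

\begin{proof}
In $Q_{2r}(z_0)$ put
\[
D(t,x)=w(t+\theta,x)-q(t,x)+\delta+\delta r^{-2}(t-t_0+4r^2).
\]
By \eqref{eq:int}, $\cL w\le1-M$, so $\cL D\le0$ by (a). By (b) and monotonicity, $D\ge0$. By (c), $D\ge C_d\delta$ on a ball of radius $r/4$ in the bottom of the cylinder. The lower bound for the Dirichlet heat kernel gives $D(t_0,\cdot)\ge c_dC_d\delta$ in $\overline{B_r(x_0)}$, with $c_d$ dimensional. Hence $w(t_0+\theta,\cdot)\ge(c_dC_d-6)\delta$ there, and we take $C_d=7/c_d$.
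\end{proof}

\begin{prop}\label{prop:pieces}
$\Sigma$ is a countable union of sets $\{(f(\xi),\iota(\xi)):\xi\in E\}$, where $E\subset\R^k$ is bounded, $\iota$ is Lipschitz, and
\[
|f(\xi)-f(\bar\xi)|\le C|\xi-\bar\xi|^\lambda .
\]
Here $(k,\lambda)=(d-1,2)$ or $(k,\lambda)=(d-2,3/2)$.
\end{prop}

\begin{proof}
Let $z_0=(t_0,x_0)\in\Sigma$. Put $(k,\lambda,\beta)=(d-1,2,1)$ if $z_0$ is a collision point, and $(k,\lambda,\beta)=(d-2,\frac32,\frac12)$ otherwise. Fix a countable dense family of $k$-dimensional subspaces. We claim that there are a member $\Pi$ of this family, a unit vector $e$ and $n\in\N$ such that, for all $r\le1/n$ and with $\delta=nr^{\lambda+\beta}$:
\begin{enumerate}
\item $|M|\le\delta/r^2$ in $Q_{3r}(z_0)$;
\item condition (b) of Lemma~\ref{lem:clean} holds;
\item $v\ge r^\beta/n$ on $[t_0-4r^2,t_0+1/n]\times B_{r/4}(x_0+re)$;
\item if $w(t_0,x)=0$ and $|x-x_0|\le1/n$, then $\operatorname{dist}(x-x_0,\Pi)\le\frac12|x-x_0|$.
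\end{enumerate}
Indeed, by Theorem~\ref{thm:LM}(b) the ice near $z_0$ lies within distance $o(\rho)$ of $\ker A$, and $\dim\ker A\le k$. This gives (4). At a collision point, (1)--(3) follow from Lemma~\ref{lem:gain} and Proposition~\ref{prop:cubic}. At the other singular points $\delta=nr^2$. Then (1) holds because $M$ is bounded, and (2) holds with $q=|x-x_0|^2/(2d)$. Finally, (3) follows from Lemma~\ref{lem:barrier}(b), with $\tilde x$ orthogonal to $\ker A$.

Split $\Sigma$ into countably many pieces on which $k$, $\Pi$ and $n$ are constant and whose Euclidean diameter is less than $1/n$. Let $z_0$ and $z_1=(t_1,x_1)$ lie in the same piece, with $\theta=t_1-t_0\ge0$. Take any $r$ with $|x_1-x_0|<r\le1/n$. Property (1) at $z_1$ gives condition (a) of Lemma~\ref{lem:clean}, and (2) at $z_0$ gives (b). By (3) at $z_0$, condition (c) holds if $\theta r^\beta/n\ge C_d\delta$. But $w(z_1)=0$, so (c) must fail. Letting $r\downarrow|x_1-x_0|$, we find
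\[
t_1-t_0\le C_dn^2|x_1-x_0|^\lambda .
\]
Moreover $w(t_0,x_1)=0$, so (4) shows that the projection of $x_1-x_0$ onto $\Pi$ has length at least $\frac12|x_1-x_0|$. This projection therefore parametrizes the piece as claimed.
\end{proof}

\subsection{Completing the proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (i) was proved in Section~\ref{sec:reg}. For (ii) and (iii) it suffices to treat one of the sets in Proposition~\ref{prop:pieces}. Extending $f$ and $\iota$ by continuity, we may assume that $E$ is compact. Cover $E$ by the $O(r^{-k})$ cubes $Q$ of a grid of mesh $r$ that meet it. Let $\omega(Q)\le Cr^\lambda$ be the oscillation of $f$ on $E\cap Q$.

The set is covered by $O(r^{-k-2+\lambda})$ parabolic cylinders of radius $Cr$. Since $k+2-\lambda\le d-1$, and $\iota$ is Lipschitz, (ii) follows.

Let $d\ge3$. We have
\[
\sum_Qr^{d-3}\omega(Q)\to0\qquad\text{as }r\to0 .
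\]
If $k=d-2$, the sum is $O(r^{1/2})$. If $k=d-1$, this is Lemma~\ref{lem:sard} with $a=1$. Let $n_r(t)$ be the number of cubes with $t\in f(E\cap Q)$. Then $\int r^{d-3}n_r(t)\,dt\to0$. By Fatou's lemma along a sequence of radii, $\liminf r^{d-3}n_r(t)=0$ for almost every $t$. For such $t$, the section of the set at time $t$ is $\cH^{d-3}$-null.

Let $d=2$. A set with $k=0$ is a single point. For $k=1$, Lemma~\ref{lem:sard} with $a=1/2$ gives $\sum_Q\omega(Q)^{1/2}\to0$, so $\cH^{1/2}(f(E))=0$.

As $T$ was arbitrary, the theorem follows. So does the corollary: $\cH^0(\Sigma_t)=0$ means $\Sigma_t=\emptyset$, and the singular times form a closed subset of $(0,\infty)$ because $\Sigma$ is closed and $\T^d$ is compact.
\end{proof}

\appendix
\section{A covering lemma}

The quadratic bound in Proposition~\ref{prop:pieces} is exactly critical for $d=3$. The additional gain comes from a chaining argument that is familiar from proofs of the Morse--Sard theorem.

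\begin{lem}\label{lem:sard}
Let $E\subset\R^k$ be compact, $k\ge1$, and let $f:E\to\R$ satisfy $|f(\xi)-f(\bar\xi)|\le C|\xi-\bar\xi|^2$. Let $Q$ run through the cubes of a grid of mesh $r$ that meet $E$, and let $\omega(Q)$ be the oscillation of $f$ on $E\cap Q$. Then for every $a>0$
\[
\sum_Qr^k\big(\omega(Q)/r^2\big)^a\to0\qquad\text{as }r\to0 .
\]
\end{lem}

\begin{proof}
Fix $n\in\N$ and divide each cube into $n^k$ equal subcubes. Suppose that all subcubes of $Q$ meet $E$. Then any two points of $E\cap Q$ are joined by a chain in $E$ with at most $Cn$ steps of length at most $Cr/n$. Hence $\omega(Q)\le Cr^2/n$, and such cubes contribute at most $Cn^{-a}$ to the sum.

Every other cube satisfies $|Q\setminus E|\ge n^{-k}|Q|$. Since $E$ is compact, $\sum_Q|Q\setminus E|\to0$. So the total volume of these cubes tends to zero, and on each of them $\omega(Q)/r^2\le C$. The upper limit of the sum is therefore at most $Cn^{-a}$, and $n$ was arbitrary.
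\end{proof}

\end{document}
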